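\documentclass[a4paper,11pt]{article}
\usepackage[leqno]{amsmath}
\usepackage{amssymb,amsthm,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\CC}{\mathbb{C}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\NN}{\mathbb{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ux}{\underline{x}}
\newcommand{\hy}{\hat{y}}
\newcommand{\dv}{\operatorname{\underline{dim}}}
\newcommand{\ext}{\operatorname{ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Spec}{\operatorname{Spec}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
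\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\title{Positive gradings and canonical bases for cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Markov cluster algebra has a grading in which every cluster variable has positive degree, and this prevents the usual link between the algebra and its cluster category. We show that positive gradings, understood tropically, are the only possible obstruction to two basic finiteness properties of skew-symmetric cluster algebras.

Suppose that a quiver has no positive tropical grading, which is the condition of having enough global monomials. We prove that all of its non-degenerate potentials are Jacobi-finite. We deduce that, for any coefficients of full rank, the generic Caldero--Chapoton functions and the theta functions are both bases of the upper cluster algebra. No reddening sequence is needed.

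In particular, every locally acyclic skew-symmetric cluster algebra has a Hom-finite cluster category, and the full Fock--Goncharov conjecture holds for those of full rank.
\end{abstract}

\section{Introduction}

Two finiteness problems lie behind much of the work on bases of cluster algebras. The first is categorical. Amiot \cite{Amiot} attaches a Hom-finite $2$-Calabi--Yau category to a quiver with potential, but only if its Jacobian algebra is finite dimensional. The second comes from the conjecture of Fock and Goncharov \cite{FG} that an upper cluster algebra has a canonical basis indexed by tropical points. Gross, Hacking, Keel and Kontsevich \cite{GHKK} constructed the candidates for this basis, the theta functions, but these are a priori infinite series.

Both problems are usually solved by exhibiting a reddening sequence, that is, a sequence of mutations from a cluster-tilting object to its shift. Given one, the Jacobian algebra is finite dimensional \cite{BDP} and the theta functions form a basis \cite{GHKK}. So do the generic Caldero--Chapoton functions, by a theorem of Qin \cite{Qin} extending that of Gei\ss, Leclerc and Schr\"oer \cite{GLS}. Such sequences have been found one family at a time; see for example \cite{SW,CGGLSS,BM}. A weaker and more geometric hypothesis, that of having \emph{enough global monomials}, was isolated in \cite{GHKK}. It is shown there to imply that the theta functions span an algebra containing the upper cluster algebra. Whether the two algebras are equal was left open.

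Gradings give a simple reason why a reddening sequence may fail to exist. In the graded cluster categories of Grabowski \cite{Grabowski} and Grabowski and Pressland \cite{GP}, degrees are additive on triangles, so the shift functor reverses them. As observed in \cite{GP}, the Markov cluster algebra has a grading with all cluster variables in positive degree, and so its reachable objects cannot be closed under the shift.

Our main goal is to show that this kind of positivity is responsible for every failure of finiteness. To do so we allow exchange relations to be inhomogeneous, keeping the smaller of the degrees of their two monomials, and call the result a tropical grading. Having no positive tropical grading is the same as having enough global monomials. For a quiver with this property, we prove that every non-degenerate potential has finite dimensional Jacobian algebra (Theorem~\ref{t:finite}). We then prove that, for any coefficients of full rank, the generic functions and the theta functions are bases of the upper cluster algebra (Theorem~\ref{t:bases}). Thus in skew-symmetric type, enough global monomials imply the full Fock--Goncharov conjecture.

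The key step is to extract a grading from an infinite dimensional Jacobian algebra. Such an algebra has arbitrarily large modules with simple top and simple socle. Using the $3$-Calabi--Yau property, we show that their dimension vectors assign to each cluster variable a degree bounded below independently of the module. After rescaling, they converge to a positive tropical grading. The passage to bases uses Qin's dominance order and Plamondon's generic characters \cite{Plamondon}.

The hypothesis is easily checked for Muller's locally acyclic cluster algebras \cite{Muller}, and we obtain both conclusions for this entire class (Theorem~\ref{t:locacyc}). Previously, as far as we know, they were available only when a reddening sequence had been found, as Bucher and Machacek did for Banff quivers \cite{BM}. We do not prove that a locally acyclic quiver has a reddening sequence (see \cite{Mills,BM} for this problem), but show that these consequences hold regardless. Since we use quivers with potential, the skew-symmetrisable case is not covered.

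\section{Preliminaries}

We work over $\CC$ and write $[a]_+=\max(a,0)$. Let $Q$ be a finite quiver with vertices $1,\dotsc,r$ and no loops or $2$-cycles. Let $B$ be an $n\times r$ integer matrix such that, for $i,j\leq r$, the entry $b_{ij}$ is the number of arrows $j\to i$ minus the number of arrows $i\to j$. We say that $B$ has \emph{full rank} if its rank is $r$. This property is preserved by mutation \cite{BFZ}, and holds for principal coefficients.

The seeds $(\ux_t,B_t)$ are indexed by the vertices $t$ of the $r$-regular tree, with initial seed $(\ux,B)$ at $t_0$. The frozen variables $x_{r+1},\dotsc,x_n$ are always inverted, and we do not count them as cluster variables. We write $\cA\subseteq\cU$ for the cluster algebra and the upper cluster algebra, and set $\hy_{t,j}=\ux_t^{B_te_j}$ for $j\leq r$. When discussing a single mutation from $t$ to $t'$ in direction $k$, we omit the subscript $t$ and use a prime for $t'$.

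\subsection{Tropical gradings}

A real grading of the coefficient-free cluster algebra of $Q$, in the sense of \cite{Grabowski,GP}, is a vector $G\in\RR^r$ giving the same degree to the two monomials of each exchange relation. We drop this requirement as follows.

\begin{definition}
A \emph{tropical grading} of $Q$ is a family of vectors $G_t\in\RR^r$ such that, for each mutation in direction $k$, we have $G_j'=G_j$ for $j\ne k$ and
\begin{equation}\label{e:frieze}
G_k+G_k'=\min\Big(\sum_{i\leq r}[b_{ik}]_+G_i,\ \sum_{i\leq r}[-b_{ik}]_+G_i\Big).
\end{equation}
It is \emph{positive} if it is not identically zero and every entry of every $G_t$ is non-negative.
\end{definition}

Such families are also known as tropical friezes \cite{Guo}. Any vector $G=G_{t_0}$ extends uniquely to a tropical grading, and if one $G_t$ is zero then all are. Padding $G$ with zeros to a vector in $\RR^n$, we obtain a valuation $\nu_G$ on $\CC(\ux)$, given on Laurent polynomials by
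\[\nu_G\Big(\sum_ac_a\ux^a\Big)=\min\{G\cdot a:c_a\ne0\}.\]

\begin{lemma}\label{l:valuation}
The entries of $G_t$ are the values of $\nu_G$ on the cluster variables of $\ux_t$. Hence a non-zero $G$ is positive if and only if $\nu_G\geq0$ on $\cA$.
\end{lemma}

\begin{proof}
Each cluster variable is a ratio of polynomials in $\ux$ with non-negative coefficients. On such ratios $\nu_G$ takes sums to minima, so it takes the exchange relation to \eqref{e:frieze}.
\end{proof}

In \cite{GHKK}, a cluster variety is said to have enough global monomials if every non-zero tropical point is negative on some global monomial. We always allow real tropical points here. In our setting the global monomials are the cluster monomials, in which frozen variables may have negative exponents. A tropical point that is non-negative on all of them must vanish on the frozen variables, so the condition says exactly that $Q$ has no positive tropical grading. It is independent of the frozen rows of $B$, and is unchanged if the arrows of $Q$ are reversed.

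\subsection{Quivers with potential}

Let $W$ be a non-degenerate potential on $Q$; one exists by \cite{DWZ1}. Its Jacobian algebra $\Lambda$ is the quotient of the completed path algebra by the closed ideal generated by the cyclic derivatives of $W$. We call $W$ \emph{Jacobi-finite} if $\dim\Lambda<\infty$. All $\Lambda$-modules will be finite dimensional, and hence nilpotent. We denote the simple modules by $S_k$, and the dimensions of $\Hom_\Lambda$ and $\Ext^1_\Lambda$ by $\hom$ and $\ext$. The $F$-polynomial of a module $M$ is $F_M(y)=\sum_e\chi(\mathrm{Gr}_e(M))y^e$, where $\mathrm{Gr}_e(M)$ is the variety of submodules of dimension vector $e$.

We need two facts, neither of which requires Jacobi-finiteness. For both we take $n=r$.

\begin{theorem}[Derksen--Weyman--Zelevinsky {\cite[Theorem~5.1]{DWZ2}}]\label{t:DWZ}
Each cluster variable has the form $\ux^gF_M(\hy)$ for some $\Lambda$-module $M$ and some $g\in\ZZ^r$ with $g_k\geq\ext(S_k,M)-\hom(S_k,M)$ for all $k$.
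\end{theorem}

Equality holds here except for the initial variables, for which $M=0$. The second fact is that all $\Lambda$-modules $N$ and $Y$ satisfy
\begin{equation}\label{e:euler}
\dv Y\cdot B\dv N=\ext(N,Y)-\hom(N,Y)-\ext(Y,N)+\hom(Y,N).
\end{equation}
Indeed, by Keller and Yang \cite{KY}, the $\Lambda$-modules form the heart of a t-structure on a $3$-Calabi--Yau triangulated category. The right-hand side is the negative of the Euler form of this category. It is therefore additive in each variable, and it agrees with the left-hand side on simple modules.

\subsection{Pointed families}\label{s:pointed}

Assume now that $B$ has full rank. A \emph{tropical point} is a family $g$ of vectors $g_t\in\ZZ^n$ related by
\begin{equation}\label{e:trop}
g_k'=-g_k,\qquad g_i'=g_i+[b_{ik}]_+[g_k]_+-[-b_{ik}]_+[-g_k]_+\quad(i\ne k).
\end{equation}
It is determined by $g_{t_0}$, which is arbitrary. Following \cite{Qin}, we say that $f\in\cU$ is \emph{pointed} at $g$ if for every $t$ we have $f=\ux_t^{g_t}F_t(\hy_t)$, with $F_t$ a polynomial of constant term $1$. A \emph{pointed family} consists of one element $f_g$ pointed at $g$ for each tropical point $g$.

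The exchange relation gives
\begin{equation}\label{e:monomial}
\ux^g=\begin{cases}(\ux')^{g'}(1+\hy_k^{-1})^{g_k}&\text{if }g_k\geq0,\\(\ux')^{g'}(1+\hy_k)^{g_k}&\text{if }g_k\leq0.\end{cases}
\end{equation}
Thus the condition that $\ux_t^{g_t}F_t(\hy_t)$ be independent of $t$ is a system of identities in the algebraically independent elements $\hy_j$, involving only $Q$ and the first $r$ entries of $g$. It follows that the polynomials of a pointed element for one matrix of full rank also define pointed elements for any other with the same quiver.

\begin{theorem}[Plamondon {\cite[Theorem~1.3]{Plamondon}}]\label{t:generic}
Let $W$ be non-degenerate and Jacobi-finite, and let $I_k$ be the injective envelope of $S_k$. For $g\in\ZZ^n$, let $M$ be the kernel of a general map $\bigoplus_{k\leq r}I_k^{[-g_k]_+}\to\bigoplus_{k\leq r}I_k^{[g_k]_+}$. Then the generic function $L_g=\ux^gF_M(\hy)$ lies in $\cU$ and is pointed at the tropical point determined by $g$.
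\end{theorem}

For the version with coefficients see also \cite{GLFS} and \cite[\S5]{Qin}.

The theta functions of \cite{GHKK} give, for each $g$ and $t$, a formal series $\vartheta_{g,t}=\ux_t^{g_t}F(\hy_t)$, where $F$ is now a power series of constant term $1$. This power series does not depend on the frozen rows of $B$ or the frozen entries of $g$. We use the following result.

\begin{theorem}[{\cite[Theorem~6.8]{GHKK}}]\label{t:theta}
Suppose that $B$ has principal coefficients and let $f\in\cU$. There are scalars $c_g$, independent of $t$, such that $f=\sum_gc_g\vartheta_{g,t}$ for every $t$. The sum converges in the adic topology defined by the principal coefficients at $t$.
\end{theorem}

The \emph{full Fock--Goncharov conjecture} \cite[Definition~0.6]{GHKK} asserts that all of the theta functions are Laurent polynomials, and that they form a basis of $\cU$. When this holds, the basis contains the cluster monomials and has non-negative integer structure constants \cite[Theorem~0.3]{GHKK}.

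\section{Positive gradings from Jacobian algebras}

In this section $n=r$, and $\Lambda$ is the Jacobian algebra of a non-degenerate potential. We first estimate the degree of a cluster variable with respect to the dimension vector of a module.

\begin{lemma}\label{l:estimate}
Let $\ux^gF_M(\hy)$ be a cluster variable, as in Theorem~\ref{t:DWZ}. For any submodule $N\subseteq M$ and any $\Lambda$-module $Y$, we have
\[\dv Y\cdot(g+B\dv N)\geq-\hom(Y,M/N)-\hom(N,Y).\]
\end{lemma}

\begin{proof}
Write $\epsilon(Y,M)=\ext(Y,M)-\hom(Y,M)$. A short exact sequence $0\to Y'\to Y\to Y''\to0$ gives an exact sequence
\begin{align*}
0\to\Hom(Y'',M)&\to\Hom(Y,M)\to\Hom(Y',M)\\
&\to\Ext^1(Y'',M)\to\Ext^1(Y,M)\to\Ext^1(Y',M),
\end{align*}
so $\epsilon(Y,M)\leq\epsilon(Y',M)+\epsilon(Y'',M)$. Applying this along a composition series of $Y$, and using $\epsilon(S_k,M)\leq g_k$, we find
\[\dv Y\cdot g\geq\epsilon(Y,M).\]
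Next, the exact sequence
\[0\to\Hom(Y,N)\to\Hom(Y,M)\to\Hom(Y,M/N)\to\Ext^1(Y,N)\to\Ext^1(Y,M)\]
shows that $\epsilon(Y,M)\geq\epsilon(Y,N)-\hom(Y,M/N)$. Finally, \eqref{e:euler} reads
\[\dv Y\cdot B\dv N=\epsilon(N,Y)-\epsilon(Y,N).\]
Adding, we obtain $\dv Y\cdot(g+B\dv N)\geq\epsilon(N,Y)-\hom(Y,M/N)$, and $\epsilon(N,Y)\geq-\hom(N,Y)$.
\end{proof}

The two error terms are controlled by the top and the socle of $Y$ respectively. We can make both of these small at the same time.

\begin{lemma}\label{l:modules}
If $\Lambda$ is infinite dimensional, then for each $l$ there is a $\Lambda$-module $Y$ with simple top, simple socle and $\dim Y>l$.
\end{lemma}

\begin{proof}
Let $\mathfrak m$ be the arrow ideal of the completed path algebra and $J$ the Jacobian ideal. Suppose that $\mathfrak m^l\subseteq J+\mathfrak m^{l+1}$. Iterating, $\mathfrak m^l\subseteq J+\mathfrak m^{l'}$ for all $l'$. Since $J$ is closed, this gives $\mathfrak m^l\subseteq J$, and so $\dim\Lambda<\infty$.

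Hence some path $p$ of length $l$ is non-zero in the finite dimensional quotient $\Lambda_l$ of the completed path algebra by $J+\mathfrak m^{l+1}$. Let $P$ be the indecomposable projective $\Lambda_l$-module containing $p$. Choose a submodule $K\subseteq P$ maximal among those not containing $p$, and set $Y=P/K$. As a non-zero quotient of $P$, this module has simple top. Each of its non-zero submodules contains the image of $p$, so it has simple socle. Since $\mathfrak m^lY\ne0$, we have $\dim Y>l$.
\end{proof}

\begin{theorem}\label{t:finite}
If $Q$ has no positive tropical grading, then every non-degenerate potential on $Q$ is Jacobi-finite.
\end{theorem}

\begin{proof}
Suppose that $\Lambda$ is infinite dimensional, and choose modules $Y_l$ as in Lemma~\ref{l:modules}. Each $Y_l$ is cyclic, so $\hom(Y_l,L)\leq\dim L$ for every module $L$. The dual of $Y_l$ is also cyclic, so $\hom(L,Y_l)\leq\dim L$.

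Let $x=\ux^gF_M(\hy)$ be a cluster variable. Every exponent occurring in $x$ has the form $g+B\dv N$ for some submodule $N\subseteq M$. By Lemma~\ref{l:estimate},
\begin{equation}\label{e:bound}
\dv Y_l\cdot(g+B\dv N)\geq-\dim(M/N)-\dim N=-\dim M.
\end{equation}
The vectors $\dv Y_l/\dim Y_l$ lie in the standard simplex, so a subsequence converges to some $G\ne0$, chosen independently of $x$. Dividing \eqref{e:bound} by $\dim Y_l$ and passing to the limit gives $\nu_G(x)\geq0$. As $x$ was arbitrary, $G$ is a positive tropical grading by Lemma~\ref{l:valuation}.
\end{proof}

\begin{remark}{\ }
\begin{enumerate}[label=(\roman*)]
\item By \cite{Amiot}, the cluster category of $(Q,W)$ is then Hom-finite and $2$-Calabi--Yau, and has a cluster-tilting object with endomorphism algebra $\Lambda$. It is thus a generalised cluster category in the sense used in \cite{GP}.
\item The number $\dim M$ in \eqref{e:bound} is the total degree of the $F$-polynomial of $x$, which does not depend on $W$. We may therefore let the potential vary with $l$. This shows that, without a positive tropical grading, $\dim\Lambda$ is bounded uniformly over all non-degenerate potentials.
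\end{enumerate}
\end{remark}

\section{Bases of upper cluster algebras}

Throughout this section $B$ has full rank. For tropical points $g$ and $h$, write $h\preceq_tg$ if $h_t\in g_t+B_t\NN^r$. This is Qin's dominance order. We call a set of tropical points \emph{$t$-bounded} if the vectors $g_t$ of its elements lie in $E+B_t\NN^r$ for some finite set $E\subseteq\ZZ^n$. Positive tropical gradings appear here for a second time, as the directions in which such sets can escape to infinity.

\begin{lemma}\label{l:bounded}
Suppose that $Q$ has no positive tropical grading. Then a set of tropical points that is $t$-bounded for every $t$ is finite.
\end{lemma}

\begin{proof}
We first claim that, for any tropical grading, the real vectors $B_tG_t$ satisfy \eqref{e:trop}. Consider a mutation in direction $k$, and set
\[g=BG,\qquad p=\sum_j[b_{kj}]_+G_j,\qquad q=\sum_j[-b_{kj}]_+G_j.\]
Then $g_k=p-q$, and $G_k'=\min(p,q)-G_k$ by skew-symmetry. Clearly $(B'G')_k=-g_k$. For $i,j\ne k$ we have $b_{ik}'=-b_{ik}$ and $b_{ij}'=b_{ij}+[b_{ik}]_+[b_{kj}]_+-[-b_{ik}]_+[-b_{kj}]_+$. Hence
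\begin{align*}
(B'G')_i&=g_i+[b_{ik}]_+p-[-b_{ik}]_+q-b_{ik}\min(p,q)\\
&=g_i+[b_{ik}]_+[p-q]_+-[-b_{ik}]_+[q-p]_+,
\end{align*}
which proves the claim.

Now suppose that an infinite set is $t$-bounded for every $t$. Since it is $t_0$-bounded, it contains a sequence $g^{(l)}$ with $g^{(l)}_{t_0}=a+Be^{(l)}$, where $a$ is fixed, $e^{(l)}\in\NN^r$ and $|e^{(l)}|\to\infty$. We may assume that $e^{(l)}/|e^{(l)}|$ converges to some $G\ne0$. The transformations \eqref{e:trop} are continuous and commute with positive scalars, so the claim shows that $g_t^{(l)}/|e^{(l)}|$ converges to $B_tG_t$ for each $t$. By $t$-boundedness, this limit lies in the closed cone $B_t\RR_{\geq0}^r$. Since $B_t$ is injective, $G_t$ has non-negative entries. Thus $G$ is a positive tropical grading, a contradiction.
\end{proof}

Fix a seed $t$ and, for each $g$, a series $f_g=\ux_t^{g_t}F(\hy_t)$ with $F$ of constant term $1$. An \emph{expansion} of $f\in\cU$ at $t$ is an identity $f=\sum_gc_gf_g$ in which the support of $c$ is $t$-bounded. Each monomial then receives only finitely many contributions. We will repeatedly use the following observation.
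\begin{quote}
$(*)$ If $g$ is $\preceq_t$-maximal in the support of $c$, then $\ux_t^{g_t}$ has coefficient $c_g$ in $f$.
\end{quote}
It shows that expansions at $t$ are unique, and that $g_t$ lies in $E+B_t\NN^r$ whenever $c_g\ne0$, where $E$ is the set of exponents of $f$ in the seed $t$.

It also gives a criterion for $t$-boundedness. Grade the Laurent ring of $t$ so that each $\hy_{t,j}$ has non-negative degree, and suppose that $f=\sum_gc_gf_g$ with only finitely many terms $\ux_t^{g_t}$, $c_g\ne0$, below any given degree. Then each element of the support lies below only finitely many others, hence below a maximal one, so the support is $t$-bounded by $(*)$. In particular, the sum in Theorem~\ref{t:theta} is an expansion at every $t$.

The analogue of that theorem for pointed families is due to Qin \cite[\S4]{Qin}. We include a proof, since we are working without his standing assumption of a reddening sequence.

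\begin{lemma}\label{l:expansion}
Let $(f_g)$ be a pointed family and let $f\in\cU$. Then there are scalars $c_g$ such that $f=\sum_gc_gf_g$ is an expansion at every seed.
\end{lemma}

\begin{proof}
By uniqueness, it is enough to find a common expansion at two seeds $t$ and $t'$ related by mutation in direction $k$. The algebra $\cU$ is contained in the intersection of their Laurent rings, which by \cite[Lemma~4.1]{BFZ} is
\[R=\CC[x_k,x_k',x_j^{\pm1}:j\ne k].\]
As $B_t$ has full rank, we can give the variables of $\ux_t$ integer degrees such that $\hy_k$ has degree zero and the other $\hy_j$ have positive degree. The exchange relation is then homogeneous, so $R$ and the two Laurent rings are compatibly graded. Moreover, $\hy_k'=\hy_k^{-1}$, and $\hy_j'$ has the same degree as $\hy_j$ for $j\ne k$.

Set $z_g=\ux^g$ if $g_k\geq0$, and $z_g=(\ux')^{g'}$ otherwise. These elements form a homogeneous basis of $R$. We claim that $z_g$ is the homogeneous component of $f_g$ of lowest degree. By symmetry we may assume that $g_k\geq0$. The component in question is
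\[\ux^gP(\hy_k)=(\ux')^{g'}P'(\hy_k^{-1})\]
for polynomials $P$ and $P'$ of constant term $1$. By \eqref{e:monomial}, $(1+\hy_k^{-1})^{g_k}P(\hy_k)=P'(\hy_k^{-1})$. The right-hand side involves no positive power of $\hy_k$, so $P=1$, as claimed.

We may therefore cancel the components of $f$ one degree at a time. This gives $f=\sum_gc_gf_g$, with only finitely many terms below any given degree. By the criterion above, it is an expansion at both $t$ and $t'$.
\end{proof}

We can now prove our main result.

\begin{theorem}\label{t:bases}
Suppose that $Q$ has no positive tropical grading and that $B$ has full rank.
\begin{enumerate}[label=(\roman*)]
\item Every pointed family is a basis of $\cU$.
\item For every non-degenerate potential on $Q$, the generic functions $L_g$ form a basis of $\cU$.
\item Every theta function is a Laurent polynomial, and the theta functions form a basis of $\cU$. That is, the full Fock--Goncharov conjecture holds.
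\end{enumerate}
\end{theorem}

\begin{proof}{\ }
\begin{enumerate}[label=(\roman*)]
\item Linear independence follows from the uniqueness of expansions. For $f\in\cU$, the expansion of Lemma~\ref{l:expansion} has support that is $t$-bounded for every $t$. It is therefore a finite sum, by Lemma~\ref{l:bounded}.

\item The potential is Jacobi-finite by Theorem~\ref{t:finite}. Hence the $L_g$ form a pointed family by Theorem~\ref{t:generic}, and (i) applies.

\item Assume first that $B$ has principal coefficients. Fix a non-degenerate potential, and so a pointed family $(L_g)$ as in (ii). For a tropical point $g$, the set
\[D(g)=\{h:h\preceq_tg\text{ for all }t\}\]
is finite by Lemma~\ref{l:bounded}. Note that $D(h)\subseteq D(g)$ whenever $h\in D(g)$.

Expand $L_h$ in theta functions using Theorem~\ref{t:theta}. Since $L_h$ is pointed at $h$, applying $(*)$ in each seed shows that the support lies in $D(h)$, and that $\vartheta_{h,t}$ has coefficient $1$. Thus a finite unitriangular matrix, independent of $t$, expresses $(L_h)_{h\in D(g)}$ in terms of $(\vartheta_{h,t})_{h\in D(g)}$. Inverting it, we see that $\vartheta_{g,t}$ is a finite linear combination of the $L_h$, with coefficients independent of $t$.

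Hence the series $\vartheta_{g,t}$ are the Laurent expansions of a single element of $\cU$, pointed at $g$. So the theta functions form a pointed family. By Section~\ref{s:pointed}, the same is then true for any $B$ of full rank, and (i) completes the proof.\qedhere
\end{enumerate}
\end{proof}

\begin{remark}
These bases respect every grading in the sense of \cite{GP}. If $\mathbb{A}$ is an abelian group and $H\in\mathbb{A}^n$ satisfies $B^{\mathrm{T}}H=0$, then each $\hy_j$ has degree zero, so an element pointed at $g$ is homogeneous of degree $g_{t_0}\cdot H$. Each homogeneous component of $\cU$ thus has a generic basis and a theta basis, both indexed by the vectors of the corresponding degree.
\end{remark}

\section{Examples}

\subsection{Locally acyclic cluster algebras}

Freezing a set $S$ of cluster variables in one seed produces a new cluster algebra. If this is equal to $\cA[x^{-1}:x\in S]$, it is called a cluster localisation of $\cA$. Following Muller \cite{Muller}, we say that $\cA$ is \emph{locally acyclic} if $\Spec\cA$ is covered by cluster localisations, each having a seed whose mutable quiver is acyclic. In this case $\cA=\cU$ \cite{Muller,Muller2}.

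\begin{theorem}\label{t:locacyc}
Suppose that $\cA$ is locally acyclic. Then $Q$ has no positive tropical grading, and so every non-degenerate potential on $Q$ is Jacobi-finite. If moreover $B$ has full rank, then the generic functions and the theta functions are bases of $\cA$.
\end{theorem}

\begin{proof}
Let $G$ be a positive tropical grading. By Lemma~\ref{l:valuation}, the set $\mathfrak p=\{f\in\cA:\nu_G(f)>0\}$ is a prime ideal of $\cA$. Choose an acyclic cluster localisation whose spectrum contains $\mathfrak p$, obtained by freezing a set $S$. Then $\nu_G$ vanishes on $S$.

Let $t$ be a seed containing $S$ in which the remaining cluster variables span an acyclic quiver. The support of $G_t$ is non-empty and spans an acyclic full subquiver, so we may choose a source $k$ of this subquiver. One of the two sums in \eqref{e:frieze} is then zero. Hence mutating $t$ in direction $k$ gives $G_k'=-G_k<0$, a contradiction. The remaining statements follow from Theorems~\ref{t:finite} and~\ref{t:bases}.
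\end{proof}

\begin{remark}
The ideal $\mathfrak p$ contains a variable from every cluster. A positive tropical grading is therefore centred in the deep locus, that is, the complement of the cluster tori, studied in \cite{BeyerMuller,CGSS}. In particular, our theorems also apply to any skew-symmetric cluster algebra without deep points.
\end{remark}

\subsection{Cluster algebras equal to their upper cluster algebras}

The next result gives two further classes to which Theorem~\ref{t:bases} applies. The argument for the second is essentially the one used in \cite[Proposition~0.14]{GHKK} to produce enough global monomials.

\begin{proposition}
Suppose that $B$ has full rank and $\cA=\cU$. Then $Q$ has no positive tropical grading, provided that either
\begin{enumerate}[label=(\alph*)]
\item $Q$ has a Jacobi-finite non-degenerate potential, or
\item $\cU$ is finitely generated and $\Spec\cU$ is smooth.
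\end{enumerate}
\end{proposition}

\begin{proof}
Suppose that $G$ is positive, so that $\nu_G\geq0$ on $\cU$. In case (a), the element $L_{-e_i}\in\cU$ contains the monomial $x_i^{-1}$. Hence $G_i\leq0$ for all $i$, and so $G=0$, a contradiction.

In case (b), consider $\Omega=\bigwedge_{i=1}^ndx_i/x_i$. Up to sign this form is independent of the seed, so it is regular and nowhere vanishing on each cluster torus. Every function regular on all of these tori lies in $\cU$, so the complement of their union has codimension at least $2$. Thus $\Omega$ is regular and nowhere vanishing on $\Spec\cU$.

Let $\mathfrak p\ne0$ be the centre of $\nu_G$, as in the previous proof. By smoothness, there are $f_1,\dotsc,f_n\in\cU_{\mathfrak p}$, with $f_1$ in the maximal ideal, such that $df_1\wedge\dotsb\wedge df_n=u\Omega$ for a unit $u$ of $\cU_{\mathfrak p}$. Then $\nu_G(u)=0$. On the other hand, $u=\det(x_i\,\partial f_j/\partial x_i)$, and the derivations $x_i\,\partial/\partial x_i$ do not decrease $\nu_G$. Hence $\nu_G(u)\geq\sum_j\nu_G(f_j)>0$, a contradiction.
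\end{proof}

The argument for (a) also applies to a quiver with a reddening sequence, since in that case each $-e_i$ is the $g$-vector of a cluster variable. So Theorems~\ref{t:finite} and~\ref{t:bases} include, in skew-symmetric type, the results on finiteness and bases recalled in the introduction. We do not know whether there is a quiver having neither a reddening sequence nor a positive tropical grading.

\subsection{Quivers with positive gradings}

We end with two examples of the construction in Theorem~\ref{t:finite}.

\begin{example}
Let $Q$ be the Markov quiver, with arrows $a_1,a_2\colon1\to2$, $b_1,b_2\colon2\to3$ and $c_1,c_2\colon3\to1$. The potential $c_1b_1a_1+c_2b_2a_2$ is non-degenerate \cite{DWZ1}. Its Jacobian algebra has uniserial modules of every length, obtained by following the arrows $a_1,b_2,c_1,a_2,b_1,c_2$ repeatedly. Their normalised dimension vectors converge to $\frac13(1,1,1)$, and we recover the grading discussed in \cite{GP}. This quiver also has a Jacobi-finite non-degenerate potential, so the existence of a single such potential does not rule out a positive grading.
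\end{example}

\begin{example}
Let $Q$ consist of an oriented triangle with four arrows along each side, together with a fourth vertex joined to one corner by a single arrow. Its exchange matrix has Pfaffian $\pm4$, so $Q$ has no non-zero real grading in the ordinary sense.

For any potential, the Jacobian algebra of the triangle has four arrows and four relations starting at each vertex. It is infinite dimensional by the Golod--Shafarevich inequality, since $1-4s+4s^2$ has the root $s=1/2$. Hence no potential on $Q$ is Jacobi-finite, and $Q$ has a positive tropical grading by Theorem~\ref{t:finite}. That theorem would therefore be false if we allowed only ordinary gradings.
\end{example}

\end{document}
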